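\documentclass{amsart}

\usepackage{amsmath,amsthm,amssymb}

\renewcommand{\geq}{\geqslant}
\renewcommand{\leq}{\leqslant}
\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\m}{\mathfrak m}
\newcommand{\Frac}{\operatorname{Frac}}
\newcommand{\Sol}{\operatorname{Sol}}
\newcommand{\Syz}{\operatorname{Syz}}
\newcommand{\ini}{\operatorname{in}}
\newcommand{\gd}{\operatorname{gd}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem*{theoremA}{Theorem A}
\newtheorem*{theoremB}{Theorem B}
\newtheorem*{theoremC}{Theorem C}
\newtheorem*{theoremD}{Theorem D}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\newtheorem*{question}{Question}
\numberwithin{equation}{section}

\begin{document}

\title{Optimal degree bounds for syzygies over Pr\"ufer domains}
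\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the syzygies of any number of polynomials of degree at most $d$
in $N\geq 2$ variables over a Pr\"ufer domain are generated in degree at most
$2(d^2/2+d)^{2^{N-2}}$. For fixed $N$ and $d\to\infty$ this bound is
asymptotically exact over every Pr\"ufer domain which is not a field, already
for three polynomials. We prove the corresponding results for systems of
equations. Our examples also show that Gr\"obner bases over an infinite field
can have degree $d^{2^{N-O(1)}}$.
\end{abstract}

\maketitle

\section*{Introduction}

This paper determines, up to terms of lower order, the best uniform degree
bound for syzygies in polynomial rings over Pr\"ufer domains. Given a
(commutative) ring $R$ and integers $N,d,m\geq 1$, let
$\beta_R(N,d,m)\in\N\cup\{\infty\}$ be the least $\beta$ with the following
property: for every $n$ and every $m\times n$-matrix $A$ over
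$R[X]=R[X_1,\dots,X_N]$ with entries of total degree $\leq d$, the module of
solutions to $Ay=0$ is generated by vectors of degree $\leq\beta$. Throughout
we put
$$\beta_R(N,d)=\beta_R(N,d,1),\qquad \mu=\tfrac14\, m(m+1)d^2 .$$

\begin{theoremA}
If $R$ is a Pr\"ufer domain and $N\geq 2$, then
$$\beta_R(N,d,m)\leq 2(\mu+md)^{2^{N-2}}.$$
In particular, $\beta_R(N,d)\leq 2(d^2/2+d)^{2^{N-2}}$.
\end{theoremA}

For fields, doubly exponential bounds go back to Hermann \cite{Hermann} and
Seidenberg \cite{Seidenberg}. For almost Dedekind domains such as $\Z$,
Aschenbrenner \cite{A-membership} obtained the bound
$(2d)^{2^{O(N\log(N+1))}}$. In \cite[Theorem~A]{A-bounds} he proved that a
bound depending only on $N$, $d$ and $n$ exists for all Pr\"ufer domains. That
proof gives no value, and he asked whether the bound can be taken doubly
exponential \cite[Section~3, Example~(5)]{A-bounds}. Ducos, Valibouze and
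Yengui \cite{DVY} later gave an algorithm computing syzygies over valuation
domains, but we know of no earlier explicit bound for Pr\"ufer domains.
Theorem~A answers the question, removes the dependence on $n$, and improves the
bound for $\Z$. Its proof follows Hermann's method. As in
\cite{A-membership}, we divide by a minor whose reduction modulo a maximal
ideal is nonzero. The new points are to work with homogeneous equations, to
select the minor by means of the Gauss valuation, and to keep track of the
degrees of all rows and columns. The resulting recursion resembles the one in
Dub\'e's bound for Gr\"obner bases \cite{Dube}.

The next theorem shows that neither the exponent nor the constants in the
leading term of Theorem~A can be improved.

\begin{theoremB}
Let $R$ be a domain which is not a field.
\begin{enumerate}
\item If $N\geq 2$ and $\mu\geq 2^{N-2}md$, then
$$\beta_R(N,d,m)\geq 2\bigl(\mu-2^{N-2}md\bigr)^{2^{N-2}}.$$
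\item If $N,d\geq 3$, then
$\beta_R(N,d)\geq 2\bigl(\frac{d-1}{2}\bigr)^{2^{N-1}}$. Moreover,
$\beta_R(N,d)\geq d^{2^{N-6}}$ for all $N\geq 1$ and $d\geq 2$.
\item For $0<\varepsilon<1$ there is a $d_0$, depending only on $\varepsilon$,
such that
$$\beta_R(N,d)\geq 2\bigl((1-\varepsilon)d^2/2\bigr)^{2^{N-2}}
\qquad\text{for all $d\geq d_0$ and $N\geq 2$.}$$
\end{enumerate}
\end{theoremB}

Except for the second inequality in (2), the examples have only $m+2$
unknowns. For $m=1$ they are equations $f_0y_0+f_1y_1+ay_2=0$ with $a\in R$.
Together with a variant of an example of Soublin \cite{Soublin}, the two
theorems give a dichotomy.

\begin{theoremC}
Let $R$ be an integrally closed domain which is not a field. If $R$ is not a
Pr\"ufer domain, then $\beta_R(N,d)=\infty$ for all $N,d\geq 1$. If $R$ is a
Pr\"ufer domain, then:
\begin{enumerate}
\item $d^{2^{N-6}}\leq\beta_R(N,d)\leq 2d^{2^{N-1}}$ for all $N\geq 1$ and
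$d\geq 2$;
\item $\beta_R(N,d,m)\sim 2\mu^{2^{N-2}}$ as $md\to\infty$, for each fixed
$N\geq 2$;
\item $\bigl(\beta_R(N,d)/2\bigr)^{1/2^{N-2}}\sim d^2/2$ as $d\to\infty$,
uniformly in $N\geq 2$.
\end{enumerate}
\end{theoremC}

We obtain Theorem~B from a statement about Gr\"obner bases. For a field $K$,
let $\gamma_K(N,d)$ be the largest degree of a minimal generator of an initial
ideal of $J$, where $J$ ranges over the ideals of $K[X]$ generated in degree
$\leq d$ and all monomial orders are allowed.

\begin{theoremD}
For every infinite field $K$, the estimates \textup{(1)--(3)} of
Theorem~\textup{C}, with $m=1$, hold for $\gamma_K(N,d)$ in place of
$\beta_R(N,d)$. In particular, for fixed $N\geq 2$,
$$\gamma_K(N,d)\sim 2(d^2/2)^{2^{N-2}}\qquad(d\to\infty),$$
and this growth is attained by ideals with two generators and the
lexicographic order.
\end{theoremD}

The main point here is the lower bound. Dub\'e \cite{Dube} bounded the degrees
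in a Gr\"obner basis by $2(d^2/2+d)^{2^{N-1}}$; see \cite{HPS,MR} for
refinements. The best earlier lower bound known to us is Yap's improvement
\cite{Yap} of the construction of Mayr and Meyer \cite{MM}. It is roughly
$d^{2^{N/2}}$, and so spends two variables each time the degree is squared. We
spend one, by repeatedly passing to the double locus of a projection. The tool
is Green's theory of partial elimination ideals \cite{Green}. Conca and Sidman
\cite{CS} used it to compute the regularity of the lexicographic generic
initial ideal of a smooth complete intersection curve in $\mathbb P^3$, which
in characteristic zero gives the lower bound $\sim d^4/2$ for $N=3$. Ahn, Kwak
and Song \cite{AKS} carried out two projections for smooth surfaces on a
quadric in $\mathbb P^4$. We find reducible complete intersections for which
any number of projections can be controlled.

We do not determine the exact value of $\beta_R(N,d)$. Also, Theorem~B says
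nothing about $\beta_K$ for a field $K$.

\subsection*{Organization of the paper}
Section~\ref{Prelim} fixes notation. Theorem~A is proved in
Section~\ref{Upper}. In Section~\ref{Partial} we reduce Theorem~B to a problem
about initial ideals and study a single projection, and in
Section~\ref{Lower} we construct the examples. Section~\ref{Consequences}
contains the proofs of Theorems~C and D, with applications to Artinian rings
and to ideal membership over $\Z$.

\section{Preliminaries}\label{Prelim}

\subsection*{Rings and modules}
We write $\Sol(A)$ for the module of solutions to $Ay=0$. The degree of a
vector or matrix of polynomials is the largest total degree of an entry. The
localizations of a Pr\"ufer domain, or of any semihereditary ring, at maximal
ideals are valuation domains. We count the unit ideal among the ideals of
height $\geq 2$. Thus an ideal in a polynomial ring over a field has height
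$\geq 2$ if and only if its elements have greatest common divisor $1$.

\subsection*{Gauss valuations}
Let $V$ be a valuation domain with maximal ideal $\m$ and fraction field $K$,
let $S$ be a polynomial ring over $V$, and put $S_K=S\otimes_V K$. The
{\bf Gauss ring} $W=S_{\m S}$ is a valuation domain with maximal ideal $\m W$,
and $W\cap S_K=S$. It is faithfully flat over $V$, and its residue field is
infinite if $S$ has at least one variable. Finitely generated torsion-free
$W$-modules are free.

\subsection*{Initial ideals}
Let $K$ be an infinite field. Zero sets $Z(J)$ are taken over an algebraic
closure $\overline K$. A condition holds for {\bf generic} values of some
parameters if it holds on a nonempty Zariski open set. Such a set contains
points with coordinates in $K$, and we always choose those.

For an ideal $J$ of $K[X]$ let $\gd(J)$ be the least $e\in\N$ such that the
initial ideal $\ini(J)$ is generated in degree $\leq e$. Unless stated
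otherwise the order is lexicographic, with $X_1>X_2>\cdots$. Then
$\gd(J)\geq\gd\bigl(J\cap K[X_i,\dots,X_N]\bigr)$ for all $i$. Taking $i=N$
gives:
\begin{equation}\label{points}
\text{if $Z(J)$ is finite and $X_N$ takes $T$ values on it, then
$\gd(J)\geq T$.}
\end{equation}
When we work with a homogeneous ideal $J$ of $K[X_1,\dots,X_{N+1}]$, the
notation $\gd(J)$ always means $\gd(J|_{X_{N+1}=1})$.

\section{Homogeneous Linear Equations over Pr\"ufer Domains}\label{Upper}

Fix $d,m\geq 1$, and define a nondecreasing sequence of integers by
\begin{equation}\label{rec}
b_1=md,\qquad b_{j+1}=\binom{b_j+1}{2}+m\binom{d+j}{j+1}-1 .
\end{equation}
We prove the following more precise form of Theorem~A.

\begin{theorem}\label{upper}
Let $R$ be a ring whose localizations at maximal ideals are valuation domains,
and let $A\in R[X]^{m\times n}$ have degree $\leq d$. Every $y\in\Sol(A)$ is a
linear combination of solutions of degree $\leq b_N$, with coefficients of
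degree $\leq\max\{0,\deg y-b_N\}$.
\end{theorem}

\subsection*{The elimination step}
Let $V$ be a valuation domain with infinite residue field, let
$S=V[x_0,\dots,x_r]$, and let $\m$, $K$, $W$ be as in Section~\ref{Prelim}. A
{\bf system} over $S$ is a pair $(G,s)$, where $G$ is a graded free
$S_K$-module of finite rank and $s=(s_1,\dots,s_n)$ is a tuple of homogeneous
elements of $G$ of specified degrees $\sigma_i\geq 0$. Put
$$\Syz(s)=\Bigl\{y\in\bigoplus_i S(-\sigma_i):\sum_i y_is_i=0\Bigr\},
\qquad c(G)=\sum_l\max\{0,-\rho_l\},$$
where the $\rho_l$ are the degrees in a homogeneous basis of $G$. Consider the
free $W$-module $L=\sum_i Ws_i\subseteq G\otimes\Frac(S)$. A set $B$ of
indices is a {\bf Gauss basis} if $(s_i)_{i\in B}$ is a basis of $L$. By
Nakayama's Lemma, this holds if and only if the images form a basis of
$L/\m L$. In particular Gauss bases exist. The {\bf weight} of $B$ is
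$\sum_{i\in B}\sigma_i$.

\begin{lemma}\label{step}
Let $r\geq 1$ and $\delta,e,b\in\N$. Let $(G,s)$ be a system over $S$ with all
$\sigma_i\leq\delta$ and with a Gauss basis of weight $\leq e$, and suppose
that $b\geq\delta+e+c(G)$. After a $V$-linear change of variables, there is a
system $(G',s')$ over $S'=V[x_0,\dots,x_{r-1}]$ such that:
\begin{enumerate}
\item $G'$ is a quotient of $G$ as a graded $S'_K$-module;
\item the entries of $s'$ have degree $\leq b-1$, and $s'$ has a Gauss basis
of weight $\leq\binom b2$;
\item if $\Syz(s')$ is generated in degree $\leq b'$, then $\Syz(s)$ is
generated in degree $\leq\max\{b,b'\}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $B$ be the given Gauss basis. Write the $s_i$ as columns with respect to a
homogeneous basis of $G$. Choose $|B|$ rows in which the columns indexed by
$B$ have nonzero determinant, and discard the other rows. This replaces $G$ by
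a quotient, does not increase $c(G)$, and preserves the linear relations among
the $s_i$ over $\Frac(S)$. So we may assume that $G$ has rank $|B|$.

Scale the determinant by an element of $K^\times$ to obtain a form
$\Delta\in S\setminus\m S$. Its degree is
$$D=\sum_{i\in B}\sigma_i-\sum_l\rho_l\leq e+c(G),$$
so that $\delta+D\leq b$. As $V/\m$ is infinite, after a $V$-linear change of
variables and multiplication by a unit we may assume that $\Delta$ is monic of
degree $D$ in $x:=x_r$. Put
$$F=\sum_{i\in B}S_Ks_i,\qquad G'=G/F,\qquad
s'=\bigl(x^as_j+F\bigr)_{j\notin B,\ 0\leq a<D}.$$
By Cramer's Rule $\Delta G'=0$, so $G'$ is finitely generated over $S'_K$. The
inclusion $F\to G$ is a map of free $S'_K$-modules. Modulo
$x_0,\dots,x_{r-1}$ its determinant is a nonzero multiple of $x^D$. So the
reduced map is injective, with a cokernel of dimension $D$ over $K$. Hence
$\operatorname{Tor}_1^{S'_K}(G',K)=0$, and the graded $S'_K$-module $G'$ is
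free of rank $D$. Thus $(G',s')$ is a system satisfying (1).

For (3), let $M$ be the graded module of all tuples $(y_j)_{j\notin B}$ over
$S$ with $\sum_j y_js_j\in F$. For such a tuple, the coordinates of
$\sum_j y_js_j$ with respect to $(s_i)_{i\in B}$ lie in $S_K$. They also lie
in $W$, because $B$ is a Gauss basis. So they lie in $S$. Consequently,
forgetting the coordinates in $B$ is a graded isomorphism $\Syz(s)\to M$. Now
$M$ contains $\Delta$ times each unit vector, and these elements have degree
$\leq\delta+D\leq b$. By division by $\Delta$, they generate $M$ together with
the tuples in $M$ of $x$-degree $<D$. The latter form a graded $S'$-module
isomorphic to $\Syz(s')$. This proves (3).

For (2), the entries of $s'$ have degree $\leq\delta+D-1\leq b-1$. Let $L'$ be
their span over the Gauss ring $W'$ of $S'$. Since $\Delta\in S'[x]$ is monic
of degree $D$ and kills $G'$, we have $xL'\subseteq L'$. Thus $U=L'/\m L'$ is
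a vector space of dimension $\leq D$ over $k'=W'/\m W'$, and it is generated
as a $k'[x]$-module by the images of the $s_j$, $j\notin B$. Filter $U$ by
adjoining these generators one at a time, and let $l_j$ be the dimension of
the cyclic quotient contributed by $s_j$. The elements $x^as_j$ with $a<l_j$
give a basis of $U$, hence a Gauss basis of $s'$. As $\sum l_j\leq D$, its
weight is at most
$$\sum_j\Bigl(l_j\delta+\binom{l_j}{2}\Bigr)\leq D\delta+\binom D2\leq
\binom{\delta+D}{2}\leq\binom b2.\qedhere$$
\end{proof}

\subsection*{Iteration}

\begin{proof}[Proof of Theorem~\ref{upper}]
Let $S=R[x_0,\dots,x_N]$. Homogenize all entries of $A$ to degree $d$, and let
$M$ be the kernel of the resulting graded map $S^n\to S(d)^m$. Setting $x_0=1$
identifies $M_t$ with the set of solutions of degree $\leq t$. So it suffices
to show that $M_{t+1}=S_1M_t$ for $t\geq b_N$. This can be checked after
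localizing at each maximal ideal of $R$ and making a faithfully flat
extension. Passing to a Gauss ring, we may therefore assume that $R=V$ is a
valuation domain with infinite residue field.

Now $M=\Syz(s^{(0)})$, where $s^{(0)}$ is the tuple of columns, all of degree
$0$, in $G_0=S_K(d)^m$. Applying Lemma~\ref{step} $N$ times gives systems
$(G_j,s^{(j)})$ over polynomial rings in $N+1-j$ variables. In the first
application we take $\delta=e=0$ and $b=c(G_0)=b_1$.

Let $j\geq 1$. By part (1) of the lemma, the reduction of $G_j$ modulo the
remaining variables is a graded quotient of $K[z_1,\dots,z_j](d)^m$, where the
$z_i$ are the eliminated variables. Hence
$$c(G_j)\leq m\sum_{t=0}^{d-1}(d-t)\binom{t+j-1}{j-1}=m\binom{d+j}{j+1}.$$
By induction and \eqref{rec}, the lemma therefore applies to $(G_j,s^{(j)})$,
for $j<N$, with $\delta=b_j-1$, $e=\binom{b_j}{2}$ and $b=b_{j+1}$.

The last system is over a polynomial ring in one variable, and the entries of
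$s^{(N)}$ have degree $<b_N$. A homogeneous syzygy of degree $\geq b_N$ is
divisible by that variable, and the quotient is a syzygy because $G_N$ is
free. So $\Syz(s^{(N)})$ is generated in degree $<b_N$. By part (3) of the
lemma, $M$ is generated in degree $\leq b_N$.
\end{proof}

\begin{proof}[Proof of Theorem~\textup{A}]
Put $\theta=md+1$. Then $b_2+\theta=2(\mu+md)$. For $j\geq 2$, \eqref{rec}
gives $b_j\geq m\binom{d+j-1}{j}$, whence $m\binom{d+j}{j+1}\leq db_j$.
Therefore
$$b_{j+1}+\theta\leq \tfrac12b_j^2+\bigl(d+\tfrac12\bigr)b_j+\theta-1\leq
\tfrac12(b_j+\theta)^2 .$$
By induction, $b_N+\theta\leq 2(\mu+md)^{2^{N-2}}$.
\end{proof}

\begin{remark}
If $R$ is semihereditary, then it is coherent, so the solutions of degree
$\leq b_N$ form a finitely generated $R$-module. Theorem~\ref{upper} thus
gives both uniformity functions asked for in \cite[Section~3]{A-bounds}. In
the notation used there, one can take $\beta=b_N$ and $\delta(N,d,e,n)=e$.
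\end{remark}

\section{Initial Ideals and Projections}\label{Partial}

In this section and the next, $K$ is an infinite field.

\subsection*{From initial ideals to syzygies}
For $A\in K[X]^{m\times n}$ and $\lambda\in K^m$ put
$$(A:\lambda)=\bigl\{h\in K[X]:h\lambda\in A\cdot K[X]^n\bigr\}.$$
For $m=1$ and $\lambda=1$ this is the ideal generated by the entries of $A$.
The next lemma is an arithmetic form of the usual flat degeneration of an
ideal to its initial ideal.

\begin{lemma}\label{transfer}
Let $R$ be a domain which is not a field, and let $K=\Frac(R)$. If $A$ has
degree $\leq d$, then $\gd(A:\lambda)\leq\beta_R(N,d,m)$ for every monomial
order.
\end{lemma}

\begin{proof}
Let $g_1,\dots,g_l$ be a monic Gr\"obner basis of $J=(A:\lambda)$. Choose
weights $e_1,\dots,e_N\in\N$ for the variables such that the leading monomial
of each $g_i$ has larger weight than its other monomials. Let $\m$ be a
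maximal ideal of $R$. As $\m\neq 0$, there is a nonzero $t\in\m$ which
multiplies all coefficients of the $g_i$ into $\m$. The substitution
$X_j\mapsto t^{-e_j}X_j$ changes neither $\deg A$ nor $\ini(J)$. After making
it and rescaling, we may assume that the $g_i$ are monic, lie in $R[X]$, and
satisfy $g_i\equiv\ini(g_i)\bmod\m$. By the division algorithm, they generate
the ideal $J_0=J\cap R[X]$ of $R[X]$.

Scale $A$ to have entries in $R[X]$. Choose $0\neq a\in R$ such that
$a\lambda\in R^m$ and $ag_i\lambda\in A\cdot R[X]^n$ for all $i$. The last
coordinates $z$ of the solutions over $R[X]$ to
$$Ay+az\lambda=0$$
are then exactly the elements of $J_0$. So $J_0$ is generated in degree
$\leq\beta_R(N,d,m)$. The same is true of its image in $(R/\m)[X]$, which is
the monomial ideal generated by the $\ini(g_i)$.
\end{proof}

\subsection*{The derived ideal}
Let $P$ be a polynomial ring over $K$, and let $J\subseteq P[x]$ be an ideal
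of height $\geq 2$. Its first partial elimination ideal \cite{Green} is
$$J^{(1)}=\{a\in P: ax+b\in J\text{ for some $b\in P$}\}.$$
It contains $J\cap P\neq 0$. Write $J^{(1)}=h\cdot\partial J$, where $h$ is a
greatest common divisor of its elements. We call $\partial J$ the
{\bf derived ideal} of $J$. It has height $\geq 2$, and it does not change if
$x$ is replaced by $x+p$ with $p\in P$. We write $\partial^k$ for the result
of eliminating the first $k$ variables in this way, one after another.

\begin{lemma}\label{formal}
Let $J\subseteq P[x]$ have height $\geq 2$.
\begin{enumerate}
\item If $P\to\widetilde P$ is a flat homomorphism to a polynomial ring over a
field, then $\partial\bigl(J\widetilde P[x]\bigr)=(\partial J)\widetilde P$.
\item Suppose that the variables have positive degrees, that $J$ is
homogeneous, and that $u\in P$ is a variable of degree $1$. Then $\partial J$
is homogeneous, and $\partial(J|_{u=1})=(\partial J)|_{u=1}$.
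\item If $x$ is the largest variable, then $\gd(J)\geq\gd(\partial J)$.
\end{enumerate}
\end{lemma}

\begin{proof}
The ideal $J^{(1)}$ is the annihilator of the class of $x$ in the $P$-module
$P[x]/(J+P)$, so its formation commutes with flat base change. By going-down,
flat extension preserves the property of having height $\geq 2$. This gives
(1). For (2), every element of $J|_{u=1}$ comes from a homogeneous element of
$J$ of the same $x$-degree, and dehomogenization also preserves height
$\geq 2$. Part (3) follows from
$$\bigl(\ini(J):x\bigr)\cap P=\ini\bigl(J^{(1)}\bigr)
=\ini(h)\cdot\ini(\partial J).\qedhere$$
\end{proof}

By (2), part (3) also holds with our convention for homogeneous ideals. By
(1), we may extend scalars to $\overline K$ when computing $\partial J$. We do
so in the following lemma, which identifies $\partial J$ at a double point of
the projection along $x$.

\begin{lemma}\label{pair}
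Suppose that $J$ has height $\geq 2$ and contains a polynomial monic in $x$.
Let $q$ be a point over which $Z(J)$ has exactly two points $p_1,p_2$. Suppose
that $J=(x-\phi_i,h_i)$ locally at $p_i$, where $\phi_i,h_i\in P$ and
$h_1,h_2$ are coprime. Then $\partial J=(h_1,h_2)$ locally at $q$.
\end{lemma}

\begin{proof}
Let $O$ be the local ring of $P$ at $q$. As $p_1\neq p_2$, the element
$\phi_1-\phi_2$ is a unit of $O$. The ideals $JO[x]$ and
$(x-\phi_1,h_1)\cap(x-\phi_2,h_2)$ of $O[x]$ both contain monic polynomials.
So every maximal ideal containing one of them lies over $q$, and is $p_1$ or
$p_2$. The two ideals agree at these points, hence are equal. Thus for
$a,b\in O$ we have $ax+b\in JO[x]$ if and only if $a\phi_i+b\in h_iO$ for
$i=1,2$. Given $a$, such a $b$ exists if and only if
$a(\phi_1-\phi_2)\in(h_1,h_2)O$. Hence $J^{(1)}O=(h_1,h_2)O$. Since $h_1,h_2$
are coprime, the common divisor $h$ is a unit in $O$.
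\end{proof}

\section{Lower Bounds}\label{Lower}

We give two constructions. The first uses products of linear forms. It gives
the sharp constant, but only when $N$ is small compared with $md$. The second
uses a quadric to bring in a new variable at each step, and it works for all
$N$. Running one after the other will give part (3) of Theorem~B.

\subsection*{Arrangements of linear subspaces}
Let $E=K^r$, and let $J$ be a homogeneous ideal of height $\geq 2$ in the ring
of polynomial functions on $E$. A {\bf sheet} of $J$ is a linear subspace
$L\subseteq E$ of codimension $2$ such that $J$ agrees with the ideal $I(L)$
locally at some point of $L$, and hence on a dense open subset of $L$. There
are finitely many sheets. For $0\neq c\in E$, let $\pi\colon E\to E/Kc$ be the
projection. Let $P$ be the ring of polynomial functions on $E/Kc$, and let $x$
be a linear form with $x(c)=1$. Then $J\subseteq P[x]$, and
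$\partial J\subseteq P$ depends only on $J$ and $c$.

\begin{lemma}\label{sheets}
For generic $c$ the following holds. If $L,L'$ are sheets of $J$ with
$L+L'=E$, then $\pi L\cap\pi L'$ is a sheet of $\partial J$, and different
pairs $\{L,L'\}$ give different sheets.
\end{lemma}

\begin{proof}
Fix $L,L'$ and work over $\overline K$. For each $t\neq 0,1$, the linear map
$$L\times L'\to E,\qquad (p,p')\mapsto tp+(1-t)p'$$
is surjective. So the preimage of $Z(J)$ has codimension $\geq 2$, and the
union of these preimages over all $t\neq 0,1$ lies in a proper closed subset.
Hence there is a dense open set of pairs $(p,p')$ such that $p\neq p'$, the
line through $p$ and $p'$ meets $Z(J)$ nowhere else, $J=I(L)$ near $p$, and
$J=I(L')$ near $p'$. The linear map $(p,p')\mapsto p-p'$ is also surjective,
so a generic $c$ equals $p-p'$ for such a pair.

A generic $c$ is not in $Z(J)$. Then $J$ contains a form monic in $x$, and
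$$I(L)=(x-\phi,h),\qquad I(L')=(x-\phi',h')$$
with linear forms $\phi,\phi',h,h'\in P$, where $h$ and $h'$ define $\pi L$
and $\pi L'$. These two forms are independent, since $L+L'=E$.
Lemma~\ref{pair}, applied at $q=\pi(p)$, shows that $\pi L\cap\pi L'$ is a
sheet of $\partial J$. Finally, a sheet of $J$ whose image contains $q$ must
contain $p$ or $p'$, and so equals $L$ or $L'$. Thus $\pi L\cap\pi L'$
determines the pair $\{L,L'\}$.
\end{proof}

To iterate the lemma we need some bookkeeping. Let $\Omega_0,\dots,\Omega_m$
be disjoint nonempty finite sets of {\bf labels}. A {\bf tree} of level $0$ is
a label. A tree of level $1$ is an unordered pair of labels from different
sets $\Omega_i$. A tree of level $j\geq 2$ is an unordered pair of trees of
level $j-1$ which are {\bf disjoint}, that is, have no label in common. If
$s=2^{j-1}$, then repeatedly pairing neighbors turns a sequence of $s$
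pairwise disjoint trees of level $1$ into a tree of level $j$. Each tree of
level $j$ arises from exactly $2^{s-1}$ sequences.

Suppose that linear forms $\ell_\omega$ are attached to the labels, any three
of them independent. Put $g_i=\prod_{\omega\in\Omega_i}\ell_\omega$. Fix
distinct constants $\lambda_0=0,\lambda_1,\dots,\lambda_m\in K$, and let $J$
be the homogeneous ideal of all $h$ for which the system
\begin{equation}\label{star}
g_iy_i-g_0y_0=\lambda_ih\qquad(i=1,\dots,m)
\end{equation}
has a polynomial solution. For $m=1$ we have $J=(g_0,g_1)$. In general,
subtracting equations shows that $J\subseteq(g_i,g_j)$ for $i\neq j$.
Moreover $J$ contains $\hat g_i=\prod_{j\neq i}g_j$, as we see by taking
$y_i=0$ and $y_j=(\lambda_j-\lambda_i)\hat g_i/g_j$ for $j\neq i$. It follows
that $J$ has height $\geq 2$, and that $Z(\ell_\omega,\ell_{\omega'})$ is a
sheet of $J$ for each tree $\{\omega,\omega'\}$ of level $1$. These sheets are
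distinct.

For later use we declare each label to be either {\bf free} or {\bf tied}.

\begin{prop}\label{linear}
Let $k\geq 0$, with $k\geq 1$ if there are tied labels. One can choose the
forms $\ell_\omega\in K[x_1,\dots,x_k,u,v,z]$ so that those with tied labels
do not involve $z$ and the following holds. The ideal
$\partial^kJ\subseteq K[u,v,z]$ has distinct sheets $L_\tau$, indexed by the
trees $\tau$ of level $k+1$ which contain a free label. The form $u$ is
nonzero on each line $L_\tau$, and $v/u$ takes different values on $L_\tau$
and $L_{\tau'}$ if $\tau$ and $\tau'$ are disjoint.
\end{prop}

\begin{proof}
Let $r=k+3$ and $E=K^r$. Let $c_r$ be the last standard basis vector. Our
parameters are vectors $c_1,\dots,c_{r-1}\in E$ and linear forms $\ell_\omega$
on $E$, subject to $\ell_\omega(c_r)=0$ for tied $\omega$. For a tree
$\tau=\{\sigma,\sigma'\}$ of level $j$ define, up to sign,
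$$\ell_\tau=\ell_{\sigma'}(c_j)\,\ell_\sigma-\ell_\sigma(c_j)\,\ell_{\sigma'} .$$
This form vanishes on $c_1,\dots,c_j$, so it is a form on
$E_j=E/\langle c_1,\dots,c_j\rangle$. Put
$L_\tau=Z(\ell_\sigma,\ell_{\sigma'})\subseteq E_{j-1}$. Call a tree
{\it relevant} if its level is $\leq k$, or if its level is $k+1$ and it
contains a free label. We impose the following conditions.
\begin{itemize}
\item[(a)] The vectors $c_1,\dots,c_r$ form a basis, and any three of the
$\ell_\omega$ are independent. We denote the dual coordinates by
$x_1,\dots,x_k,u,v,z$.
\item[(b)] For each relevant tree of level $j+1\geq 2$, the forms attached to
its four subtrees of level $j-1$ are independent.
\item[(c)] For relevant $\tau$ of level $k+1$, the space $L_\tau$ is a line on
which $u\neq 0$. For two disjoint such trees the values of $v/u$ differ.
\end{itemize}
These are finitely many open conditions on an affine space, and (a) can be
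satisfied. To see that each of the others can be satisfied, take the $c_i$ to
be the standard basis. For a tree $\tau$ of level $j\leq k$, we can make
$\ell_\tau$ equal to any given form $\ell$ on $E_j$, provided that $\ell$ does
not involve $z$ if all labels of $\tau$ are tied. Indeed, by induction we may
assign $\pm\ell$ to one half of $\tau$, chosen to contain a free label if
there is one, and $x_j$ to the other half. Disjoint trees can be treated
independently. The forms on $E_{j-1}$ not involving $z$ span a space of
dimension $k+3-j$. This is at least $4$ if $j<k$. If $j=k$ it is $3$, and we
assign $z$ to a subtree with a free label. This settles (b). For (c), assign
$z$ to a half of $\tau$ with a free label and $v-au$ to the other half, where
$a\in K$ is arbitrary.

Hence there is a nonzero polynomial $\Phi$ in the parameters whose
nonvanishing implies (a)--(c). Choose first the forms $\ell_\omega$, and then
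$c_1,c_2,\dots$ in turn, so that $\Phi$ remains a nonzero polynomial in the
parameters not yet chosen. For $j\leq k$ we require in addition that the image
of $c_j$ in $E_{j-1}$ be generic in the sense of Lemma~\ref{sheets} for
$\partial^{j-1}J$.

We claim that the $L_\tau$, for relevant $\tau$ of level $j$, are distinct
sheets of $\partial^{j-1}J$. We know this for $j=1$. Assume it for some
$j\leq k$, and let $\{\tau,\tau'\}$ be relevant of level $j+1$. By (b),
$L_\tau+L_{\tau'}=E_{j-1}$. Since $c_j\notin L_\tau$, the image of $L_\tau$ in
$E_j$ is the hyperplane $Z(\ell_\tau)$, and likewise for $\tau'$. So
Lemma~\ref{sheets} gives the claim for $j+1$. The case $j=k+1$, together with
(c), is the proposition.
\end{proof}

\begin{proof}[Proof of Theorem~\textup{B(1)}]
Let $K=\Frac(R)$, which is infinite. Apply the proposition with $k=N-2$, with
$|\Omega_i|=d$ for all $i$, and with all labels free. Let $T$ be the number of
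trees of level $N-1$. Rename the variables $X_1,\dots,X_{N+1}$. After a linear
change of the last three, $X_N/X_{N+1}$ takes $T$ distinct finite values on
the lines $L_\tau$. By Lemma~\ref{formal} and \eqref{points},
$\gd(J)\geq\gd(\partial^kJ)\geq T$. By \eqref{star}, the ideal
$J|_{X_{N+1}=1}$ has the form $(A:\lambda)$ for an $m\times(m+1)$-matrix $A$
of degree $\leq d$. So $\beta_R(N,d,m)\geq T$ by Lemma~\ref{transfer}.

There are $2\mu$ trees of level $1$, and each label occurs in $md$ of them.
With $s=2^{N-2}$, there are therefore at least $(2\mu-2smd)^s$ sequences of
$s$ pairwise disjoint trees of level $1$. Hence
$T\geq 2^{1-s}(2\mu-2smd)^s=2(\mu-smd)^s$.
\end{proof}

\subsection*{Arrangements of quadrics}
Let $\Lambda=K[u,v,w]$, graded by $\deg u=\deg v=1$ and $\deg w=2$. Let
$I\subseteq\Lambda$ be a homogeneous ideal of height $\geq 2$, so that
$I|_{u=1}\subseteq K[v,w]$ has finitely many zeros. A {\bf simple point} of
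$I$ is a point $(a,b)\in K^2$ at which $I|_{u=1}$ is locally the maximal
ideal. A {\bf good pair} is an unordered pair of simple points with different
first coordinates. For $\epsilon,\kappa\in K$ define a graded homomorphism
$\iota\colon\Lambda\to\Lambda[x]$, where $\deg x=1$, by
$$u\mapsto x,\qquad v\mapsto u+\epsilon x,\qquad w\mapsto w+vx+\kappa x^2 .$$
It is flat, because $\Lambda[x]$ is the polynomial ring in $\iota(u)$,
$\iota(v)$, $\iota(w)$ and $v$. We write $\iota(I)$ for the extended ideal,
and similarly for other homomorphisms.

\begin{lemma}\label{parabola}
If $I$ has at least $T$ good pairs, then for suitable $\epsilon,\kappa$ the
ideal $I'=\partial\bigl(\iota(I)\bigr)\subseteq\Lambda$ has $T$ simple points
with pairwise different first coordinates.
\end{lemma}

\begin{proof}
Take $\epsilon$ different from the first coordinates of all zeros of
$I|_{u=1}$. For every $\kappa$ there is then a homogeneous $F\in I$ with
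$F(1,\epsilon,\kappa)\neq 0$, and a scalar multiple of $\iota(F)$ is monic
in $x$. Consider the ideal
$$I_\epsilon=\bigl\{F(x,1+\epsilon x,y):F\in I\bigr\}\subseteq K[x,y].$$
It is the dehomogenization of $I$ with respect to $v-\epsilon u$, so it has
finitely many zeros. For homogeneous $F$ we have
$F(x,1+\epsilon x,y)=x^{\deg F}F(1,\epsilon+1/x,y/x^2)$. Hence a simple point
$(a,b)$ of $I$ gives a point
$$(\xi,\eta)=\Bigl(\frac1{a-\epsilon},\frac b{(a-\epsilon)^2}\Bigr)$$
at which $I_\epsilon$ is locally the maximal ideal.

The ideal $J=\iota(I)|_{u=1}$ of $K[v,w][x]$ is obtained from $I_\epsilon$ by
substituting $y=w+vx+\kappa x^2$. So the points of $Z(J)$ over $q=(a',b')$
correspond to the zeros of $I_\epsilon$ on the curve
$$y=b'+a'x+\kappa x^2 .$$
A good pair $\{(a_1,b_1),(a_2,b_2)\}$ gives points $(\xi_1,\eta_1)$ and
$(\xi_2,\eta_2)$ with $\xi_1\neq\xi_2$. They lie on exactly one such curve,
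for which
\begin{equation}\label{slope}
a'=\frac{\eta_1-\eta_2}{\xi_1-\xi_2}-\kappa(\xi_1+\xi_2).
\end{equation}
By uniqueness of quadratic interpolation, any third zero of $I_\epsilon$ lies
on this curve for at most one value of $\kappa$. So for all but finitely many
$\kappa$, exactly two points of $Z(J)$ lie over the corresponding $q$. At
these points $J$ is locally $(x-\xi_i,h_i)$, where
$h_i=w+\xi_iv+\kappa\xi_i^2-\eta_i$. As $h_1,h_2$ generate the maximal ideal
of $q$, Lemmas~\ref{pair} and \ref{formal}(2) show that $q$ is a simple point
of $I'$.

It remains to separate the values \eqref{slope}. Regard $a'$ as a rational
function of $\epsilon$ and $\kappa$. The coefficient of $\kappa$ has poles
exactly at $\epsilon=a_1$ and $\epsilon=a_2$, so it determines $\{a_1,a_2\}$.
The remaining term then determines $\eta_1-\eta_2$, and hence $b_1$ and $b_2$.
Thus different good pairs give different functions. Choose $\epsilon$ so that
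they remain different as functions of $\kappa$, and then choose $\kappa$
generically.
\end{proof}

\begin{prop}\label{quadric}
Suppose that $I$ has at least $T\geq 3$ good pairs, and let $n\geq 3$. There
is a flat graded $K$-algebra homomorphism
$\theta\colon\Lambda\to K[X_1,\dots,X_{n+1}]$, the target having its standard
grading, such that
$$\gd\bigl(\theta(I)\bigr)\geq 2\Bigl(\frac{T-1}{2}\Bigr)^{2^{n-3}} .$$
\end{prop}

\begin{proof}
Let $\iota$ and $I'$ be as in the lemma. Given a flat graded homomorphism
$\theta'\colon\Lambda\to K[X_2,\dots,X_{n+1}]$, extend it by $x\mapsto X_1$
and put $\theta=\theta'\circ\iota$. Then $\theta$ is flat and graded. By
Lemma~\ref{formal}, $\partial\bigl(\theta(I)\bigr)=\theta'(I')$, and so
$\gd\bigl(\theta(I)\bigr)\geq\gd\bigl(\theta'(I')\bigr)$.

For $n=3$, let $\theta'$ send $u,v,w$ to $X_4,X_3,X_2^2$. Then
$\gd\bigl(\theta'(I')\bigr)\geq T$ by \eqref{points}. For $n>3$, obtain
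$\theta'$ by induction. This suffices, because $I'$ has at least
$\binom T2\geq 3$ good pairs and $\binom T2-1\geq(T-1)^2/2$.
\end{proof}

\begin{proof}[Proof of Theorem~\textup{B(2)}]
By Lemma~\ref{transfer}, it suffices to find ideals over $K=\Frac(R)$ which
are generated in degree $\leq d$ and have large $\gd$. Let $N,d\geq 3$ and
$e=\lfloor d/2\rfloor$. Choose distinct $a_1,\dots,a_d\in K$ and distinct
$a'_1,\dots,a'_e\in K$, and let $I=(f_0,f_1)$, where
$$f_0=\prod_{i=1}^d(v-a_iu),\qquad f_1=\prod_{j=1}^e(w-a'_ju^2).$$
The $de$ points $(a_i,a'_j)$ are simple, and they form $T=\binom d2e^2$ good
pairs. We have $T\geq d(d-1)^3/8\geq(d-1)^4/8+1$. Proposition~\ref{quadric}
with $n=N$ gives an ideal generated by two forms of degree $\leq d$ with
$\gd\geq 2\bigl((d-1)/2\bigr)^{2^{N-1}}$.

We turn to the second inequality. For $N\leq 6$ use the ideal $(X_1^d)$. For
$N\geq 7$ and $d\geq 4$ it follows from the first, as
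$\bigl((d-1)/2\bigr)^4\geq d$. Finally let $N\geq 7$ and $d\in\{2,3\}$. The
example of degree $4$, for which $T=24$, gives an ideal $(q_1q_2,q_3q_4)$ in
$N-4$ variables with $\deg q_i\leq 2$ and
$\gd\geq(23/2)^{2^{N-7}}\geq 3^{2^{N-6}}$. It is obtained from the ideal
$$(Y_1-q_1,\dots,Y_4-q_4,\ Y_1Y_2,\ Y_3Y_4)$$
by eliminating four new variables $Y_i$. If we make these the largest
variables, the latter ideal has $\gd$ at least as large.
\end{proof}

\subsection*{Combining the constructions}

\begin{proof}[Proof of Theorem~\textup{B(3)}]
Let $d$ be large, and let $s=2^{k+1}$ be the power of $2$ with
$\sqrt d/2<s\leq\sqrt d$. We may assume $k\geq 1$. If $2^{N-2}<s$, then part
(1) gives the lower bound $2(d^2/2-d^{3/2})^{2^{N-2}}$, which suffices. So
assume that $n:=N-k\geq 3$.

Apply Proposition~\ref{linear} with $m=1$, where each of $\Omega_0$ and
$\Omega_1$ consists of $d-2$ tied labels and one free label. Let
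$f_i\in\Lambda[x_1,\dots,x_k]$ be the homogenization, with respect to $u$, of
$g_i|_{u=1,\,z=w}$. Here the $x_j$ have degree $1$ and $w$ has degree $2$.
Only one factor of $g_i$ can involve $z$, so $\deg f_i\leq d$. The $f_i$ are
coprime, since the $g_i$ are. Put $I=\partial^k(f_0,f_1)\subseteq\Lambda$. By
Lemma~\ref{formal}(2),
$$I|_{u=1}=(\partial^kJ)|_{u=1,\,z=w}.$$
So the trees of level $k+1$ with a free label give distinct simple points of
$I$, and any two disjoint such trees give a good pair.

Consider the sequences of $s$ pairwise disjoint trees of level $1$ whose first
term contains the free label of $\Omega_0$ and whose last term contains that
of $\Omega_1$. Each uses $s-1$ tied labels from either set, so there are at
least $(d-s)^{2s-2}$ of them. Each gives a tree of level $k+2$ whose two
halves form a good pair. Hence the number $T$ of good pairs satisfies
$T\geq 2^{1-s}(d-s)^{2s-2}\geq 3$, and
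$$\frac{T-1}{2}\geq\frac T4\geq
\frac{1}{2d^2}\Bigl(\frac{(d-s)^2}{2}\Bigr)^s .$$
Let $\theta$ be given by Proposition~\ref{quadric}. Extend it by
$x_j\mapsto x_j$, and take $x_1,\dots,x_k$ as the largest variables. Then
$\widetilde J=\bigl(\theta(f_0),\theta(f_1)\bigr)$ is generated by two forms
of degree $\leq d$ in $N+1$ variables, and $\partial^k\widetilde J=\theta(I)$
by Lemma~\ref{formal}(1). Since $s\,2^{n-3}=2^{N-2}$, we obtain
$$\gd(\widetilde J)\geq
2\Bigl((2d^2)^{-1/s}\,\frac{(d-s)^2}{2}\Bigr)^{2^{N-2}} .$$
The factor $(2d^2)^{-1/s}(1-s/d)^2$ does not depend on $N$ and tends to $1$ as
$d\to\infty$. Now apply Lemma~\ref{transfer}.
\end{proof}

\section{Consequences}\label{Consequences}

\subsection*{Integrally closed domains and Gr\"obner bases}

\begin{proof}[Proof of Theorem~\textup{C}]
For Pr\"ufer domains, combine Theorems~A and B. Here we use that
$d^2/2+d\leq d^2$ for $d\geq 2$ and that $md/\mu\to 0$ as $md\to\infty$. For
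$N=1$ we use Theorem~\ref{upper}.

If $R$ is not a Pr\"ufer domain, there are a maximal ideal $\m$ and nonzero
$a,b\in R$ such that neither $a/b$ nor $b/a$ lies in $R_\m$. As $R_\m$ is
local and integrally closed, every polynomial over $R$ which vanishes at $a/b$
has all its coefficients in $\m$ \cite[Theorem~67]{Kaplansky}. For $k\geq 1$
consider the equation
$$(bX_1-a)y_0+b^ky_1+a^ky_2=0 .$$
It has a solution with $y_1=X_1^k$ and $y_2=-1$. For any solution,
$y_1+X_1^ky_2$ vanishes on substituting $X_1=a/b$, and so lies in $\m R[X]$.
If $\deg y_1<k$, this forces $y_2\in\m R[X]$. So the solutions of degree $<k$
do not generate, and $\beta_R(N,1)\geq k$ for every $k$.
\end{proof}

\begin{proof}[Proof of Theorem~\textup{D}]
For $m=1$, the constructions in Section~\ref{Lower} give lower bounds for
$\gd$ over any infinite field, and the ideal used for Theorem~B(1) has two
generators. For the upper bound, initial ideals are unchanged by the extension
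$K\subseteq K(t)$. So Lemma~\ref{transfer} gives
$\gamma_K(N,d)\leq\beta_{K[t]}(N,d)$, and Theorem~\ref{upper} and Theorem~A
apply.
\end{proof}

\subsection*{Rings with zero divisors}
The following corollary covers orders in number fields and all quotients of
Pr\"ufer domains. For Artinian rings it makes explicit a bound whose existence
was shown in \cite{Schoutens} (in the local case) and in \cite{A-bounds}.

\begin{cor}
Let $R$ be either an algebra over a Pr\"ufer domain $R_0$ which is generated
by $l$ elements as an $R_0$-module, or an Artinian ring of length $\leq l$.
Then for $N\geq 2$,
$$\beta_R(N,d,m)\leq 2\bigl(\tfrac14\,lm(lm+1)d^2+lmd\bigr)^{2^{N-2}} .$$
\end{cor}

\begin{proof}
In the first case write $R=R_0^l/H$. Lift the map defined by $A$ to an
$lm\times ln$-matrix $\widetilde A$ over $R_0[X]$ of degree $\leq d$. A lift
$\widetilde y$ of a given $y\in\Sol(A)$ satisfies
$\widetilde A\widetilde y+Cz=0$ for some vector $z$ over $R_0[X]$ and some
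constant matrix $C$ with columns in $H^m$. Every solution to this system maps
to a solution to $Ay=0$, so the claim follows from Theorem~A. An Artinian ring
is a finite product of local ones. By Cohen's structure theorem, each factor
falls under the first case, with $R_0$ a field or a discrete valuation ring.
\end{proof}

\subsection*{Ideal membership over the integers}
The main theorem of \cite{A-membership} is the next statement with the bound
$(2d)^{2^{O(N\log(N+1))}}(h+1)$; see also \cite{Noubissie} for recent work
over rings of $S$-integers. We insert Theorem~A into the local--global
argument of \cite{A-membership}.

\begin{cor}
Let $f_0,\dots,f_n\in\Z[X]$ have degree $\leq d$ and coefficients of absolute
value $\leq\exp(h)$, where $h\geq 0$. If $f_0\in(f_1,\dots,f_n)\Z[X]$, then
$f_0=\sum_i g_if_i$ with $g_i\in\Z[X]$ of degree
$\leq(2d)^{O(N2^N)}(h+1)$.
\end{cor}

\begin{proof}
Over $\Q$ there is such a representation with degrees at most
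$\eta=(2d)^{2^N}$, by Hermann's theorem in the form given in
\cite{A-membership}. Finding it amounts to solving $M=\binom{\eta+d+N}{N}$
linear equations. By Cramer's Rule there is an integer $a$ with
$1\leq a\leq M!\exp(Mh)$ such that $af_0$ has a representation over $\Z$ with
degrees $\leq\eta$. Let $a_0$ be the product of the primes dividing $a$, and
put $e=1+\lfloor\log_2a\rfloor$. Then $a$ divides $a_0^e$.

By Theorem~\ref{upper} with $m=1$, the ideal $(f_1,\dots,f_n):f_0$, which is
the unit ideal, is generated by polynomials $q_j$ of degree $\leq b_N$ such
that each $q_jf_0$ has a representation with degrees $\leq b_N$. By the
effective Nullstellensatz \cite{Kollar}, modulo any prime we can write
$1=\sum_j p_jq_j$ with $\deg p_jq_j\leq\nu:=\max\{3,b_N\}^{N+1}$, where we may
take $\deg p_j\leq\nu$. The Chinese Remainder Theorem gives
$p_j,r\in\Z[X]$ of degree $\leq\nu+b_N$ with $\sum_j p_jq_j=1-a_0r$. Then
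$$f_0=\bigl(1+a_0r+\cdots+(a_0r)^{e-1}\bigr)\sum_j p_j\,(q_jf_0)
+\frac{a_0^e}{a}\,r^e\,(af_0).$$
This is a representation with degrees $\leq e(\nu+b_N)+b_N+\eta$. Since $M$
and $\nu$ are at most $(2d)^{O(N2^N)}$, the claim follows.
\end{proof}

The proof of Lemma~\ref{transfer} uses a nonzero nonunit of $R$, which leaves
the following open.

\begin{question}
Is $\beta_K(N,d)\geq d^{2^{N-O(1)}}$ also when $K$ is a field?
\end{question}

\end{document}
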